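\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Covering closed symplectic manifolds by symplectic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the least number of symplectically embedded balls that cover a closed connected symplectic $2n$-manifold. It is the larger of two numbers: the number of smooth balls needed, and the number forced by the volume and the Gromov width. This answers a question of Rudyak and Schlenk, who proved the formula when the larger number is at least $2n+1$. We derive it from a covering theorem for arbitrary connected open sets, and end with some remarks on the hypotheses of that theorem.
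\end{abstract}

\section{The main theorem}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with volume form $\omega^n/n!$. A \emph{Darboux ball} of capacity $c$ in $M$ is the image of a symplectic embedding of $\{z\in\mathbb{C}^n \mid \pi|z|^2<c\}$. By Darboux's theorem finitely many such balls cover $M$, and it is a basic problem to find how many are needed. Topology gives one lower bound. Volume gives another, because the capacity of a Darboux ball is limited by obstructions such as Gromov's non-squeezing theorem \cite{G1}.

\begin{definition}
We write $S_B(M,\omega)$ for the least number of Darboux balls that cover $M$, and $B(M)$ for the least number of open sets diffeomorphic to a ball that cover $M$. The \emph{Gromov width} $\Gr(M,\omega)$ is the supremum of the capacities of Darboux balls in $M$. We put
\[
\Gamma(M,\omega)=\left\lfloor \frac{n!\,\vol(M)}{\Gr(M,\omega)^n}\right\rfloor+1,
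\qquad
\lambda(M,\omega)=\max\{B(M),\,\Gamma(M,\omega)\}.
\]
\end{definition}

The balls of a cover must overlap, so $S_B\ge\lambda$. Since $[\omega]^n\neq0$, we also have $B(M)\ge n+1$. The number $B(M)$ is classical and closely tied to the Lusternik--Schnirelmann category, see Luft \cite{Lu} and Singhof \cite{Si}. It equals $n+1$ when $M$ is simply connected \cite{RS}.

The number $S_B$ was studied by Rudyak and Schlenk \cite{RS}; see also the survey \cite{S2}. Developing an idea of Gromov, they proved that
\begin{equation}\label{eq:RS}
\lambda(M,\omega)\le S_B(M,\omega)\le\max\{\lambda(M,\omega),\,2n+1\},
\end{equation}
and they raised the question of whether $S_B=\lambda$ always holds. As far as we know, \eqref{eq:RS} is the best general estimate to date. Its proof covers $M$ by families of small disjoint cubes and carries each family into one ball. Lebesgue's covering theorem forces at least $2n+1$ such families, so with fewer balls one has to move sets that cannot be taken apart into small pieces.

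We move such sets by means of the idea behind Pelayo's computation of spaces of equivariant ball embeddings \cite{P}. An equivariant symplectic map respects momentum maps, so the momentum of a point controls where it goes, whatever happens to the angle variables \cite[Lemma 2.1]{P}. In \cite{P} this is a source of rigidity. We apply it to the local circle action around a symplectic submanifold of codimension two, where it becomes a source of flexibility: if each point of the submanifold is first given a suitable tiny momentum, then an equivariant flow moves each point by a separately prescribed distance. The second tool of \cite{P}, Alexander's trick, lets us pass cubes from one Darboux chart to another. The outcome is our main result.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$, and let $U_1,\dots,U_k$ be nonempty connected open subsets of $M$. Suppose that
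\[
k\ge B(M)\qquad\text{and}\qquad \vol(U_1)+\dots+\vol(U_k)>\vol(M).
\]
Then there are Hamiltonian diffeomorphisms $\phi_1,\dots,\phi_k$ of $M$ such that
\[
M=\phi_1(U_1)\cup\dots\cup\phi_k(U_k).
\]
\end{theorem}

When the $U_i$ are diffeomorphic to balls, both hypotheses are also necessary.

\begin{example}\label{ex:cpn}
Give the lines of $\mathbb{CP}^n$ area $1$, and let $0<c_0,\dots,c_n\le1$. By Theorem \ref{main}, for $n\ge2$ there is a cover of $\mathbb{CP}^n$ by Darboux balls of capacities $c_0,\dots,c_n$ if and only if $\sum c_i^n>1$.
\end{example}

The theorem answers the question of Rudyak and Schlenk.

\begin{prop}\label{formula}
Every closed connected symplectic manifold satisfies
\[
S_B(M,\omega)=\max\{B(M),\,\Gamma(M,\omega)\}.
\]
In particular $S_B(M,\omega)=\max\{n+1,\,\Gamma(M,\omega)\}$ if $M$ is simply connected, for instance if $M$ is toric.
\end{prop}

\begin{example}\label{ex:quadric}
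The product of two spheres of areas $1$ and $a\ge1$ has Gromov width $1$, so $S_B=\lfloor 2a\rfloor+1$. Thus the monotone $S^2\times S^2$ is the union of three Darboux balls, where \eqref{eq:RS} allows $3$, $4$ or $5$. The Grassmannians of planes in $\mathbb{C}^4$ and $\mathbb{C}^5$, with lines of area $1$, have Gromov width $1$ \cite{KT} and degrees $2$ and $5$. Their covering numbers are therefore $5$ and $7$.
\end{example}

Covering thus behaves quite differently from packing. Packings by a few balls meet obstructions other than volume \cite{G1}; see \cite{Bi,E,O} for results on when these obstructions disappear.

\section{Proof of Theorem \ref{main}}

The proof has four steps. The first two show that $n$ open sets, however small, suffice to cover a hypersurface. The third distributes the volume, and the fourth brings in the hypothesis $k\ge B(M)$. The scheme is modelled on topological engulfing \cite{St}, a symplectic version of which was studied by Laudenbach \cite{L}.

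Throughout, $2n\ge4$. We use the following conventions and elementary facts.

\begin{enumerate}
\item[i)] For $W\subset M$ open, $\Ham(W)$ is the group of time-one maps of time-dependent Hamiltonians with compact support in $W$.

\item[ii)] A \emph{handlebody} is a compact smooth domain in $M$ built from handles of index $0$ and $1$. It is a regular neighborhood of a graph, so removing it does not disconnect a connected open set that contains it.

\item[iii)] A \emph{color} is a pair $(O,U)$ of nonempty open subsets of $M$ such that $O$ is connected and every loop in $O$ is contractible in $M$. A compact set $A$ is \emph{movable} for this color if there are a connected handlebody $H\subset O$ and $\phi\in\Ham(M)$ with $A\subset\Int H$ and $\phi(H)\subset U$. Compact subsets and small compact neighborhoods of a movable set are movable. If $\psi\in\Ham(O)$ and $\psi(A)$ is movable, then $A$ is movable.

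\item[iv)] Submanifolds are embedded, but need not be closed subsets. A submanifold $P$ is \emph{nowhere coisotropic} if $(T_xP)^\omega\not\subset T_xP$ for all $x\in P$. If $E'\subset E$ are subspaces of a symplectic vector space and $E'$ is coisotropic, then $E^\omega\subset E'$. Hence submanifolds of a symplectic submanifold of positive codimension are nowhere coisotropic. So are those submanifolds of a hypersurface $S$ that are nowhere tangent to the line field $(TS)^\omega$.

\item[v)] A \emph{wall} is a finite union of compact sets, each contained in a smooth hypersurface of $M$.
\end{enumerate}

\medskip
\emph{Step 1}: Sliding a submanifold along itself.
\medskip

Here we give two ways of enlarging a movable set. The first rests on the momentum map argument described in Section 1. It is a relative of the twisting in Gromov's $h$-principle for isosymplectic maps \cite{G2} and of the lifting map in symplectic folding \cite{LM,S1}.

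\begin{lemma}\label{slide}
Fix a color $(O,U)$. Let $P\subset O$ be a submanifold and $A\subset O$ a compact set such that $A\setminus P$ is compact. Let $h$ be a time-$T$ map of a compactly supported vector field $\xi$ on $P$, extended by the identity outside $P$. Assume that either
\begin{enumerate}
\item[\textup{(a)}] $\xi_x\in(T_xP)^\omega$ for all $x\in P$, or
\item[\textup{(b)}] $P$ is nowhere coisotropic.
\end{enumerate}
If $h(A)$ is movable, then $A$ is movable.
\end{lemma}

\begin{proof}
In case (a) the covector $\omega(\xi,\cdot)$ vanishes on $TP$. It is therefore the differential along $P$ of a function that vanishes on $P$ and has compact support in $O\setminus(A\setminus P)$. The Hamiltonian flow of this function extends the flow of $\xi$, and iii) applies.

In case (b), every $x\in P$ has a neighborhood with two functions that vanish on $P$ and have nonzero Poisson bracket. Their common zero set is symplectic of codimension two. So $x$ has a Darboux neighborhood $Y\times D\subset O\setminus(A\setminus P)$, with $Y\subset\R^{2n-2}$ a ball and $D\subset\mathbb{C}$ a disc, in which $P$ is a closed submanifold of $Y\times\{0\}$.

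By fragmentation, $h$ is a finite product of end maps of isotopies of $P$, each compactly supported in one such neighborhood. Extend each of these to a compactly supported isotopy of $Y$ and split it into $C^1$-small steps. Changing one coordinate at a time, write each step as a product of diffeomorphisms $y\mapsto y+f(y)e$, where $e$ is a constant vector and $f$ has compact support. Such a diffeomorphism preserves $\{f>0\}$ and $\{f<0\}$, so it is the product of the maps defined by $(\max(f,0),e)$ and $(\max(-f,0),-e)$. We may treat the factors one by one, starting from the last. Hence it suffices to consider the case
\[
A\cap(Y\times D)\subset Y\times\{0\},\qquad h(y)=y+f(y)e,
\]
where $f\ge0$ is continuous with compact support and the segments $[y,h(y)]$ lie in $Y$.

Let $V$ be an open neighborhood of $h(A)$ with movable closure. Choose a smooth function $u$ on $Y$ with $u^2\le f$ and with $u^2$ so close to $f$ that $(y+u(y)^2e,0)\in V$ whenever $(y,0)\in A$. Let $w$ be the coordinate on $D$. For small $\varepsilon>0$ define
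\[
G_1=\varepsilon\,u(y)\,\chi(w)\operatorname{Im}w,
\qquad
G_2=\kappa\bigl(|w|^2/\varepsilon^2\bigr)\,g(y).
\]
Here $\chi$, $\kappa$ and $g$ are smooth, compactly supported and independent of $\varepsilon$. We require that $\chi=1$ near $0$, that $\kappa(r)=r$ for $0\le r\le\max u^2$, and that the Hamiltonian vector field of $g$ equals $e$ near the segments $[y,h(y)]$ with $y\in\operatorname{supp}u$.

The function $G_1$ vanishes on $\{\operatorname{Im}w=0\}$, and its time-one map sends $(y,0)$ to $(y,\pm\varepsilon u(y))$. The function $G_2$ is invariant under rotation of $w$, so its flow is equivariant and preserves the momentum $|w|^2$. On the level $|w|^2=\varepsilon^2r$ it moves $y$ by the flow of $\kappa(r)g$. The composition $\psi\in\Ham(Y\times D)$ of the two time-one maps therefore satisfies
\begin{equation}\label{eq:slide}
\psi(y,0)=\bigl(y+u(y)^2e,\;w'\bigr),\qquad |w'|=\varepsilon|u(y)|.
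\end{equation}
For small $\varepsilon$ this gives $\psi(A)\subset V$, and so $A$ is movable.
\end{proof}

The second way is a standard instance of the flexibility of subcritical isotropic submanifolds \cite{G2}.

\begin{lemma}\label{arc}
Let $H\subset V\subset W$, where $H$ is a handlebody and $V,W$ are open. Let $\gamma\subset W$ be a smooth embedded arc that meets $H$ exactly in its two endpoints, transversally. If $\gamma$ is homotopic in $W$, with fixed endpoints, to a path in $V$, then $\psi(\gamma)\subset V$ for some $\psi\in\Ham(W\setminus H)$.
\end{lemma}

\begin{proof}
Keep two short end segments of $\gamma$ fixed. By general position a homotopy of the remaining part misses the core graph of $H$, so it can be pushed out of $H$ into a collar contained in $V$. Again by general position, it can be replaced by an isotopy of embedded arcs $\gamma_t$. This isotopy is constant near the ends, the interiors of the arcs lie in $W\setminus H$, and $\gamma_1\subset V$.

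Choose a small Darboux chart in $V\setminus H$ that meets every $\gamma_t$ in the same segment of the $x_1$-axis. Replace this segment by the graph
\[
x_2=a\,\chi(x_1)\cos Nx_1,\qquad y_2=b\,\chi(x_1)\sin Nx_1,
\]
where $\chi$ is a bump function. The integral of $\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ along the graph is $\frac12abN\int\chi^2$. First increase $a$ from $0$ to a small constant, with $b=0$. Then run the isotopy, choosing $b=b(t)$ so that the total symplectic area swept out up to time $t$ is zero. For large $N$ the graph stays in the chart.

For the modified isotopy, the $1$-form $\omega(\partial_t\gamma_t,\cdot)$ on $\gamma_t$ has a primitive that vanishes near both ends. Extend this primitive to a function with compact support in $W\setminus H$ whose differential along $\gamma_t$ is $\omega(\partial_t\gamma_t,\cdot)$. These functions generate $\psi$.
\end{proof}

\begin{cor}\label{graph}
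Fix a color $(O,U)$. The union of a movable set with finitely many points and smooth embedded compact arcs in $O$ is movable.
\end{cor}

\begin{proof}
It suffices to add one arc $\gamma$ to a movable set $A$. Take $H$ and $\phi$ as in iii), and shrink $H$ slightly so that $\partial H$ is transverse to $\gamma$ and misses its endpoints. After prolonging free ends, $\gamma\setminus\Int H$ lies in finitely many disjoint arcs in $O\setminus\Int H$ with both ends on $\partial H$. Each is homotopic in $M$ to a path in $H$, because $H$ is connected and loops in $O$ contract in $M$. Apply Lemma \ref{arc} to one of them, with $W=M$ and $V=\phi^{-1}(U)$. Then $\phi\psi$ maps into $U$ the union of $H$ and a thin $1$-handle around that arc. Repeat for the other arcs.
\end{proof}

\medskip
\emph{Step 2}: Covering a wall with $n$ colors.
\medskip

A cubulated hypersurface has cells of $2n$ different dimensions. We show that each color can take two of them, in the pairs $\{1,2\},\dots,\{2n-3,2n-2\}$ and $\{0,2n-1\}$. The top cells are paired with the vertices because they are coisotropic, so that Lemma \ref{slide} slides them only along their characteristics.

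\begin{lemma}\label{wall}
For $1\le i\le n$ let $A_i$ be movable for a color $(O_i,U_i)$, and let $F\subset O_1\cap\dots\cap O_n$ be a wall. Then there are sets $A_i'\supset A_i$, movable for the same colors, whose interiors cover $F$.
\end{lemma}

\begin{proof}
We may treat $F$ one compact piece at a time. So assume that $F$ lies in a hypersurface $S\subset\bigcap O_i$, identified with an open subset of $\R^d$, $d=2n-1$, in such a way that $(TS)^\omega$ is spanned by $v=(1,\dots,1)$.

Let $X$ be the complex formed by the closed cubes of a fine coordinate grid that meet $F$, and let $X^j$ be its $j$-skeleton. If the grid is fine enough, then $X\subset S$, and $A_i$ stays movable when we add to it the cubes of $X$ that meet it. Having done so, every open cell of $X$ is contained in $A_i$ or disjoint from it. By iv), the cells of dimension less than $d$ are nowhere coisotropic. We identify each closed $j$-cell with $[-1,1]^j$ by a translation and a dilation. Let $A$ be any one of the $A_i$.

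\smallskip
\emph{Claim 1. If $1\le j\le d-2$ and $C\subset X^{j+1}\setminus X^{j-1}$ is compact, then $A\cup C$ is movable.}
\smallskip

After enlarging $C$, there is $a<1$ such that $C$ consists, in every closed $(j+1)$-cell, of the points with at most one coordinate of absolute value greater than $a$. Let $G$ be the union of the coordinate axes of these cells. By Corollary \ref{graph}, $A\cup G$ is movable.

Let $P$ be the union of the open $j$-cells not in $A$, with their centers removed. A compactly supported radial flow on $P$ takes each cube $[-a,a]^j$ as close as we like to its center, which lies in $G$. By Lemma \ref{slide}(b), the set $A\cup G\cup(C\cap X^j)$ is movable. Let $V$ be an open neighborhood of it with movable closure.

Now let $P$ be the union of the open $(j+1)$-cells not in $A$. Choose $r\in(a,1)$ such that, in each cell, the points of $C$ with some $|x_l|\ge r$ lie in $V$. Consider the vector field $\chi(x)\sum_l\zeta(x_l)\partial_l$. Here $\chi\ge0$ has compact support in the open cell and equals $1$ on $[-r,r]^{j+1}$, while $t\zeta(t)<0$ for $0<|t|<r$ and $\zeta(t)=0$ for $|t|\ge r$. The forward flow maps $C$ into itself and does not change coordinates with $|x_l|\ge r$. It moves the remaining points of $C$ uniformly towards $G$, since all but one of their coordinates lie in $[-a,a]$. After a finite time it has taken $C$ into $V$, and Lemma \ref{slide}(b) proves Claim 1.

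\smallskip
\emph{Claim 2. There is a compact neighborhood $N$ of $X^0$ in $X$ such that $A\cup N\cup C$ is movable for every compact $C\subset X\setminus X^{d-1}$.}
\smallskip

Let $G$ now be the union of the segments joining the center of each $d$-cube to its vertices. By Corollary \ref{graph}, $A\cup G$ has an open neighborhood $V$ with movable closure. For a $d$-cube $Q\subset A$ put $N_Q=Q$. The following construction is made simultaneously in all the other $d$-cubes $Q=[-1,1]^d$.

Let $p\colon Q\to\R^d/\R v$ be the projection and let
\[
\Sigma=\{x\in Q\mid \max_l x_l=-\min_l x_l\}.
\]
The cone $\Sigma$ is a continuous section of $p$ over $p(Q)$, and its part over $p(G\cap Q)$ lies in $G$. So $p(G\cap Q)$ has a compact star-shaped neighborhood $\Lambda$ in $p(Q)$ with $\Sigma\cap p^{-1}(\Lambda)\subset V$. The fiber of $p$ through a vertex is either that vertex or the diagonal $[-v,v]$, so it also lies in $G$. Hence the set of projected vertices has a compact neighborhood $\beta$ in $p(Q)$, contained in the relative interior of $\Lambda$, such that $N_Q:=p^{-1}(\beta)\subset V$. Put $N=\bigcup N_Q$. Note that $N$ has been chosen before $C$.

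We may assume that $C\cap Q=[-a,a]^d$ with $a<1$. Approximate $\Sigma$ by a smooth section $\Sigma'\subset\Int Q$ over $p(\Int Q)$, so closely that $\Sigma'\cap p^{-1}(\Lambda)\subset V$. It is transverse to $v$, hence nowhere coisotropic. Let $C'$ be the union, over the cubes $Q$, of the parts of $\Sigma'$ lying over $p(C\cap Q)$.

Use $p$ as a coordinate $y$ on $P=\Sigma'\setminus N_Q$, and consider the vector field $-\chi(y)y$. Here $\chi\ge0$ has compact support in $p(\Int Q)\setminus\beta$ and equals $1$ on $p(C\cap Q)\setminus\Lambda$. Since $\Lambda$ is a star-shaped neighborhood of $0$, the flow takes $p(C\cap Q)$ into $\Lambda$ in finite time, and so takes $C'$ into $V$. By Lemma \ref{slide}(b), $A\cup N\cup C'$ is movable.

Finally, the flow of a compactly supported multiple of $v$ on $\Int Q$, pointing towards $\Sigma'$, takes $C\cap Q$ as close as we like to $C'$. It preserves $N_Q$, which is a union of fibers of $p$. Lemma \ref{slide}(a) proves Claim 2.

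\smallskip
To finish, take $N$ from Claim 2 for the color $n$. Suppose that $1\le i\le n-1$, and that $X^{2i-2}$ is covered by the interior of $N$ in $X$ together with the interiors of $A_1',\dots,A_{i-1}'$. The uncovered part $C$ of $X^{2i}$ is compact and misses $X^{2i-2}$. By Claim 1 we can take for $A_i'$ a movable neighborhood of $A_i\cup C$. After $i=n-1$, the uncovered part $C$ of $X$ is compact and misses $X^{d-1}$. By Claim 2 we can take for $A_n'$ a movable neighborhood of $A_n\cup N\cup C$.
\end{proof}

\medskip
\emph{Step 3}: Transport of volume.
\medskip

This step is a version of the transport of small cubes used by Katok \cite{K} and by Rudyak and Schlenk \cite{RS}. Fix a smooth triangulation of $M$ whose simplices lie in Darboux charts, and let $F_0$ be its $(2n-1)$-skeleton. This is a wall, and we fix Darboux coordinates on each component of $M\setminus F_0$. An \emph{$\varepsilon$-cube} is a closed cube of the grid $\varepsilon\mathbb{Z}^{2n}$ contained in one of these components.

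\begin{lemma}\label{cubes}
Let $V\subset W$ be open subsets of $M$ with $W$ connected, and let $L\subset W\setminus F_0$ be compact with $\vol(L)<\vol(V)$. Then the following holds for all small $\varepsilon$: every compact subset of the union of the interiors of the $\varepsilon$-cubes that meet $L$ is mapped into $V$ by some element of $\Ham(W)$.
\end{lemma}

\begin{proof}
Choose a compact set $L'\subset V\setminus F_0$ with $\vol(L')>\vol(L)$, and a compact smooth domain $R\subset W\setminus F_0$ containing $L\cup L'$. Call the $\varepsilon$-cubes that meet $R$ \emph{sites}. For small $\varepsilon$, more sites lie in $V$ than meet $L$. Say that two sites are \emph{linked} if every compact subset of the interior of either one can be mapped into the interior of the other by an element of $\Ham(W)$ that is the identity on all remaining sites.

On a finite connected graph, any arrangement of unlabelled tokens can be turned into any other with the same number of tokens, by repeatedly moving a token to an empty adjacent vertex. It therefore suffices to show that the graph of links is connected.

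Sites with a common facet are linked, by a cut-off translation. So the sites that meet a given component of $R$ form a connected subgraph.

On each component $S$ of $\partial R$ choose a point where the first coordinate direction is transverse to $S$. Follow this direction out of $R$ for a short distance, to a point $x_S$. In the row of $\varepsilon$-cubes along this segment, let $Q_S$ be the last site. Compact subsets of $\Int Q_S$ can be translated along the row into a cube containing $x_S$, without disturbing other sites.

Suppose that $x_S$ and $x_{S'}$ lie in the same component $W'$ of $W\setminus R$. Any two germs of symplectic embeddings of a ball into $W'$ are isotopic: one joins the centers by a path, deforms the transition germ $\theta$ to its linear part by Alexander's trick $z\mapsto\theta(tz)/t$, and uses the connectedness of $\operatorname{Sp}(2n,\R)$. So some $\psi\in\Ham(W')$ is given near $x_S$, in our coordinates, by the translation taking $x_S$ to $x_{S'}$. It does not depend on $\varepsilon$, so for small $\varepsilon$ its support misses all sites. Combining the translations along the two rows with $\psi$ and with a translation of size $O(\varepsilon)$ near $x_{S'}$, we see that $Q_S$ and $Q_{S'}$ are linked. Since $W$ is connected, so is the graph.
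\end{proof}

\begin{lemma}\label{ball}
Let $U,R\subset M$ be connected open sets and let $0<c<\min\{\vol(U),\vol(R)\}$. Then there are a smoothly embedded closed ball $D\subset R$ of volume $c$ and $\phi\in\Ham(M)$ with $\phi(D)\subset U$.
\end{lemma}

\begin{proof}
Suppose first that $U$ and $R$ lie in a simply connected open set $W$. Apply Lemma \ref{cubes} to a compact set $L\subset R\setminus F_0$ with $c<\vol(L)<\vol(U)$. This gives a finite disjoint union $H\subset R$ of smooth closed balls, of total volume greater than $c$, and $\phi\in\Ham(W)$ with $\phi(H)\subset U$. An arc in $R\setminus\Int H$ joining two of the balls is homotopic in $W$ to a path in the connected set $\phi^{-1}(U)$. By Lemma \ref{arc} we can add a thin handle around it to $H$, after changing $\phi$ within $\Ham(W)$. Repeating this produces a single ball, which we shrink to volume $c$.

In general, $U$ and $R$ contain smooth closed balls $D_U$ and $D_R$ of volume greater than $c$, obtained by joining small disjoint balls with tubes. Let $\Omega\subset M$ be an open ball of full measure, such as the complement of a cut locus. Any smooth closed ball can be shrunk into $\Omega$ by an isotopy of $M$. So there is a path of diffeomorphisms $g_t$ with $D_U\subset g_0(\Omega)$ and $D_R\subset g_1(\Omega)$. Choose a connected open set $\Omega'$, with compact closure in $\Omega$, such that $\vol(g_t(\Omega'))>c$ for all $t$. For large $m$, any two consecutive sets in the chain
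\[
\Int D_U,\quad g_0(\Omega'),\quad g_{1/m}(\Omega'),\quad\dots,\quad g_1(\Omega'),\quad \Int D_R
\]
lie in one simply connected set $g_t(\Omega)$. Apply the first case along the chain, with volumes decreasing to $c$, using the interior of each new ball as the next target.
\end{proof}

\medskip
\emph{Step 4}: Choice of the colors and conclusion.
\medskip

If $M$ is simply connected, every color can have $O=M$. In general we must first cover the region where some colors are unavailable. We use the following results.

\begin{itemize}
\item \emph{Smooth triangulations} \cite[\S\S8--10]{M}. The PL structure defined by a smooth triangulation is unique up to PL homeomorphism. A sufficiently $C^1$-small piecewise smooth change of a smooth triangulation is a smooth triangulation. If the star of a simplex lies in a chart, then a subdivision and an arbitrarily small such change make the triangulation piecewise affine on that simplex, in that chart.

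\item \emph{PL topology} \cite{H,RoS}. A subpolyhedron of a closed PL manifold can be put in general position with finitely many others by a small PL isotopy. A compact connected PL $m$-manifold with nonempty boundary is a regular neighborhood of a polyhedron of dimension less than $m$, called a spine. A PL ball collapses to a point. If one polyhedron collapses to another, then any triangulation of the pair has a subdivision in which the collapse is simplicial and proceeds in order of decreasing dimension.

\item \emph{The theorem of Dranishnikov, Katz and Rudyak} \cite{DKR}. A closed connected manifold of dimension at least $3$ whose Lusternik--Schnirelmann category is $2$ has free fundamental group. Here the category of a point is $0$.
\end{itemize}

Given a smooth triangulation of $M$, call a subpolyhedron \emph{thin} if it lies in a union of closed $(2n-2)$-simplices on each of which $\omega$ is everywhere nondegenerate.

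\begin{lemma}\label{collapse}
Fix a color $(O,U)$. Let $K'\subset O$ be a thin polyhedron that collapses to $K$, and let $A$ be a compact set disjoint from $K'\setminus K$. If $A\cup K$ is movable, then so is $A\cup K'$.
\end{lemma}

\begin{proof}
After subdividing, it suffices to treat an elementary collapse of a smooth simplex $\tau$ from a free facet $\eta$. By iv), $\tau$ extends to a slightly larger nowhere coisotropic submanifold of $O$. Remove $A\cup K$ from this submanifold to obtain $P$.

Let $b$ be the minimum of the barycentric coordinates of $\tau$ that belong to the vertices of $\eta$, so that $\tau\cap K=\{b=0\}$. Take the constant vector field pointing from the barycenter of $\eta$ to the opposite vertex. Multiply it by a nonnegative function that has compact support in $P$ and equals $1$ on $\{b\ge\delta\}\subset\tau$. The resulting flow takes $\tau$ into $\{b\le\delta\}$ in finite time. For small $\delta$, Lemma \ref{slide}(b) applies.
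\end{proof}

\begin{lemma}\label{colors}
Let $k\ge B(M)$ and let $U_1,\dots,U_k$ be nonempty connected open sets. Let $0<v_i<\vol(U_i)$ with $\sum v_i<\vol(M)$. Then there are colors $(O_i,U_i)$, and sets $A_i$ movable for them, such that
\begin{enumerate}
\item[\textup{(a)}] the $A_i$ contain pairwise disjoint smooth closed balls $D_i$ of volume $v_i$;
\item[\textup{(b)}] the interiors of the $A_i$ cover $M\setminus(O_1\cap\dots\cap O_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall take $O_i=M\setminus S_i$ for certain walls $S_i$. Put $Z=\bigcup_{i<j}(S_i\cap S_j)$. It is enough to arrange (a) and $Z\subset\bigcup\Int A_i$. Indeed, the uncovered part of $S_i$ is then a wall contained in $O_j$ for all $j\ne i$. There are $k-1\ge n$ such colors, so Lemma \ref{wall} covers it.

Suppose first that $k=3$. Then $n=2$ and $M$ has category $2$, so $\pi_1(M)$ is free. Choose a map from $M$ to a wedge of circles that induces an isomorphism on $\pi_1$ and is smooth away from the preimage of a small neighborhood of the base point. Choose three disjoint sets, each consisting of one regular value in every circle. Their preimages are disjoint closed two-sided hypersurfaces $S_i'$, and every loop in $M\setminus S_i'$ is contractible in $M$.

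Form the graph whose vertices are the components of $M\setminus S_i'$ and whose edges are the components of $S_i'$. Delete from $S_i'$ the edges of a maximal tree, and call the result $S_i$. Then $O_i$ is connected, and by van Kampen's theorem its loops are contractible in $M$. Also $Z=\emptyset$. After applying a diffeomorphism of $M$ to the $S_i$, some connected open set $\Delta\subset\bigcap O_i$ has volume greater than $\sum v_i$. Lemma \ref{ball}, applied successively with $R=\Delta\setminus(D_1\cup\dots\cup D_{i-1})$, gives disjoint movable balls $D_i\subset\Delta$ of volume $v_i$. We take $A_i=D_i$.

Now suppose that $k\ge4$. Choose a smooth triangulation of $M$ and PL balls $B_1,\dots,B_k$ whose interiors cover $M$. Let $S_i$ be a spine of $M\setminus\Int B_i$. Then $O_i$ is the union of $B_i$ and an open collar, so it is simply connected. By general position we may assume that $\dim Z\le2n-2$ and that the triple intersections of the $S_i$ have dimension at most $2n-3$.

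Triangulate $Z$ so that the triple intersections are subcomplexes and every simplex lies in some $B_i$. Let $Z^*$ be the $(2n-3)$-skeleton and $\mathcal{T}$ the set of $(2n-2)$-simplices of this triangulation. Collapse $B_i$ simplicially to a point, in order of decreasing dimension, with $Z^*\cap B_i$ a subcomplex. Stop as soon as no simplex of dimension greater than $2n-2$ remains. This leaves a polyhedron $K_i\subset B_i$, of dimension at most $2n-2$, which contains $Z^*\cap B_i$ and collapses to a point.

Let $\Delta$ be an open $2n$-simplex of a subdivision, disjoint from all the $S_i$ and $K_i$. We now modify the triangulating homeomorphism, and carry all these polyhedra along with it. First compose it with a diffeomorphism of $M$ so that $\vol(\Delta)>\sum v_i$.

Next we make $Z\cup\bigcup K_i$ thin, by a weak form of symplectic jiggling (cf.\ \cite{BD}). Subdivide so that this set is a subcomplex and all stars lie in Darboux charts, and list the $(2n-2)$-simplices of this subdivision. Make the first one piecewise affine in its chart. A small generic displacement of the new vertices makes each of its top-dimensional pieces symplectic. This property survives further subdivision and $C^1$-small changes, so we can treat the simplices on the list one after another. If all changes are small, we still have $\vol(\Delta)>\sum v_i$.

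Choose the balls $D_i\subset\Delta$ as before. By Corollary \ref{graph}, the union of $D_i$ with the point to which $K_i$ collapses is movable. By Lemma \ref{collapse}, so is $D_i\cup K_i$, and hence so is $D_i\cup(Z^*\cap B_i)$.

For $\tau\in\mathcal{T}$ choose $i(\tau)$ with $\tau\subset B_{i(\tau)}$. The barycenter of $\tau$ lies in exactly two of the $S_j$. As $k\ge4$, it lies in $O_{j(\tau)}$ for some $j(\tau)\ne i(\tau)$. By Corollary \ref{graph} and iii), the set
\[
D_i\cup(Z^*\cap B_i)\cup\bigcup_{j(\tau)=i}\tau'
\]
is movable for the color $i$, where $\tau'$ is a small homothetic copy of $\tau$ around its barycenter. If $i(\tau)=i$, this set meets $\tau$ exactly in $\partial\tau$. Since $\tau\setminus\Int\tau'$ collapses to $\partial\tau$, Lemma \ref{collapse} allows us to add all the polyhedra $\tau\setminus\Int\tau'$ with $i(\tau)=i$. The resulting $k$ sets cover $Z$, and we take for the $A_i$ movable neighborhoods of them.
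\end{proof}

We can now assemble the proof of Theorem \ref{main}.

\begin{itemize}
\item Choose $\delta>0$ and $0<v_i<\vol(U_i)$, for $i<k$, such that
\[
0<\vol(M)-(v_1+\dots+v_{k-1})<\vol(U_k)-\delta.
\]
Let $U_k'\subset U_k$ be a nonempty connected open set of volume less than $\delta$. Apply Lemma \ref{colors} to $U_1,\dots,U_{k-1},U_k'$, with $v_k$ small. The compact set $L_0=M\setminus\bigcup\Int A_i$ lies in every $O_i$. Take a handlebody $H$ and $\phi\in\Ham(M)$ with $A_k\subset\Int H$ and $\phi(H)\subset U_k'$.

\item Since $n\le k-1$, Lemma \ref{wall} lets us enlarge $A_1,\dots,A_n$ so that their interiors cover the wall $L_0\cap(\partial H\cup F_0)$. Then
\[
L=M\setminus(\Int H\cup\Int A_1\cup\dots\cup\Int A_{k-1})
\]
is a compact subset of $L_0$, disjoint from $H\cup F_0$. With $V=\phi^{-1}(U_k)\setminus H$ we have $\vol(L)<\vol(U_k)-\delta<\vol(V)$.

\item Choose $\varepsilon$ as in Lemma \ref{cubes}, for $L$, $V$ and the connected set $W=M\setminus H$. By Lemma \ref{wall}, enlarge $A_1,\dots,A_n$ once more, so that their interiors cover the intersection of $L$ with the boundaries of the $\varepsilon$-cubes. The part $L_1$ of $L$ not covered by these interiors is a compact subset of the open cubes. So $\psi(L_1)\subset V$ for some $\psi\in\Ham(M\setminus H)$.

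\item Now $M=A_1\cup\dots\cup A_{k-1}\cup(H\cup L_1)$. For $i<k$ a Hamiltonian diffeomorphism maps $A_i$ into $U_i$, and $\phi\psi$ maps $H\cup L_1$ into $U_k$. The inverses of these maps are the required $\phi_i$. \qed
\end{itemize}

\begin{proof}[Proof of Proposition \ref{formula}]
We already know that $S_B\ge\lambda$. If $n=1$, every open set diffeomorphic to a disc is a Darboux ball, so $S_B=B\le\lambda$. Let $n\ge2$ and $k=\lambda(M,\omega)$. Since $k\ge\Gamma(M,\omega)$, we have $k\Gr(M,\omega)^n/n!>\vol(M)$. So there is a Darboux ball $U$ with $k\vol(U)>\vol(M)$. Apply Theorem \ref{main} with all $U_i$ equal to $U$.
\end{proof}

\section{Remarks on the hypotheses of Theorem \ref{main}}

The circle actions in our proof are local, and the theorem has no globally equivariant analogue. An equivariant ball in a toric manifold is the preimage of a simplex at a vertex of the momentum polytope \cite[Lemmas 2.1 and 2.3]{P}. In Example \ref{ex:cpn}, the equivariant balls centered at the $n+1$ fixed points therefore cover $\mathbb{CP}^n$ only when $\sum c_i>n$. In the products of spheres of Example \ref{ex:quadric}, no collection of equivariant open balls is a cover, because they all miss the torus over the center of the rectangle.

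The count of colors in Step 2 is optimal.

\begin{example}
Let $M$ be simply connected. Applying Lemma \ref{wall} with $O_i=M$ shows that every wall, and in particular every closed hypersurface, lies in a union of $n$ Darboux balls of arbitrarily small capacity. The wall $\mathbb{CP}^{n-1}\subset\mathbb{CP}^n$ does not lie in a union of $n-1$ contractible open sets, since $[\omega]^{n-1}$ is nonzero on it.
\end{example}

The term $\Gamma$ in Proposition \ref{formula} is due only to the roundness of the charts. Schlenk \cite[\S1.3.2, Theorem 3]{S1} proved that a single symplectic ellipsoid can fill any fraction less than one of the volume of $M$. By Theorem \ref{main}, the least number of symplectic ellipsoids that cover $M$ is therefore exactly $B(M)$.

Connectedness of the $U_i$ was used in Lemma \ref{ball}, to join many small cubes into one ball. This matters for our method, because the sets built in Step 2 connect distant parts of $M$. We do not know whether it matters for the statement.

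\begin{question}
Does Theorem \ref{main} hold for disconnected open sets? In particular, can $\mathbb{CP}^n$ be covered by $n+1$ sets, each a disjoint union of Darboux balls of arbitrarily small capacity?
\end{question}

\end{document}
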